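# Extracting Randomness from Algebraic Varieties over Fields of Polynomial Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study deterministic extraction of randomness from a random solution of an unknown system of polynomial equations over $\mathbb F_q$. For every constant $\delta>0$, we construct an explicit extractor for sets of at least $q^{\delta n}$ points of $\mathbb F_q^n$ defined by any number of equations of degree at most $d$, provided that $q$ exceeds a fixed polynomial in $n$ and $d$. It outputs almost $\delta n\log q$ bits, with error $q^{-\Omega(n)}$. Earlier constructions for this class needed either $\delta>1/2$ or a field of exponential size. No assumption is made on irreducibility, dimension or characteristic, and the result extends to polynomial images of such sets.

## 1. Introduction

A basic problem in the theory of pseudorandomness is to turn one sample from an imperfect source into nearly uniform bits. An *extractor* for a class of distributions is a fixed function that does this for every distribution in the class. A random function works whenever the class is not too large. The difficulty is to find one that can be computed efficiently.

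Dvir, Gabizon and Wigderson [DGW] asked for extractors for *algebraic sources*, the uniform distributions on the common zeros of low-degree polynomials. We treat these together with their polynomial images, a class introduced by Guo, Volk, Jalan and Zuckerman [GVJZ]. Let $X\subseteq\mathbb F_q^N$ be the nonempty zero set of any number of polynomials of degree at most $d$, and let $P\colon\mathbb F_q^N\to\mathbb F_q^n$ be a polynomial map of degree at most $d$. We call the distribution of $P(v)$, for uniform $v\in X$, an *$(N,d)$-source*. Algebraic sources are the case where $P$ is the identity.

Dvir [Dvi] gave two extractors for algebraic sources. The first handles low entropy, but needs $q>d^{\Omega(n^2)}$. The second works for $q=\mathrm{poly}(d)$, but needs entropy rate above $1/2$. The extractor of [GVJZ] recovers nearly all the entropy in any characteristic, under a non-degeneracy assumption. It needs $q$ to be polynomial in the degree of the *variety*, which is typically exponential in $n$ even for quadratic equations. Its authors name the reduction of the field size as their main open problem.

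Smaller fields have been reached for special sources. These include affine sources [BDL, GVJZ], polynomial images of the whole space in small characteristic [BG, CGZ], and varieties with few equations or with entropy rate close to one [CT, LZ]. To our knowledge, no explicit extractor was known for general quadratic varieties of rate $0.49$ over fields of size $2^{o(n)}$. There are three obstacles:

1. The estimates of Weil and Bombieri on curves save a factor $\sqrt q$ and lose a factor as large as the degree. Over small fields one must find cancellation in linearly many directions at once.
2. A set of $q^{\delta n}$ rational points may be presented by a variety of dimension close to $n$. Even square-root cancellation on that variety is useless when $\delta<1/2$.
3. Over small fields, the Lang–Weil estimate does not tell us which components carry the rational points.

We overcome these and prove the following. Logarithms are to base two.

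**Theorem 1.1 (Main theorem).** *For every $\gamma\in(0,1)$ there are constants $C,c>0$ with the following property. Let $q$ be a prime power, and let $d\ge2$ and $C\le k\le n\le N$ be integers such that*
$$k\log q\ \ge\ C\,N\Big(\log N+\log d\cdot\log\frac{2N}{k}\Big).\tag{1}$$
*There is a function $\mathsf{Ext}\colon\mathbb F_q^n\to\{0,1\}^m$, with $m\ge(1-\gamma)k\log q$, that maps every $(N,d)$-source of min-entropy at least $k\log q$ to a distribution $q^{-ck}$-close to uniform. Given the arithmetic of $\mathbb F_q$, it is computable deterministically in time $\mathrm{poly}(n,\log q)$.*

Taking $N=n$ and $k=\lfloor\delta n\rfloor$ gives the case stated in the abstract.

**Corollary 1.2.** *Fix $\gamma,\delta\in(0,1)$, let $n$ be large enough, and let $q\ge(nd)^{(2C/\delta)\log(4/\delta)}$. There is an explicit extractor, with output length at least $(1-\gamma)\lfloor\delta n\rfloor\log q$ and error $q^{-\Omega(n)}$, for all sets of at least $q^{\delta n}$ points of $\mathbb F_q^n$ defined by equations of degree at most $d$.*

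The field size in [GVJZ] remains better for varieties of small degree and for very small $k$. That of [Dvi] remains better at rates above $1/2$.

The proof has three parts. In Section 3 we show, by an elementary argument, that the rational solutions of any system have the Hilbert function of a variety whose dimension is about $\log_q$ of their number. This takes the place of the Lang–Weil estimate. In Section 4 we bound exponential sums with phase $\sum_j y_j^{E}z_j$, where $E=\lceil\sqrt q\rceil$. We regard $y^E$ as a frequency, show that the frequencies without cancellation lie on a variety of small dimension and degree, and observe that the graph of $y\mapsto y^E$ rarely meets such a variety. In Section 5 we condense the source, use these sums to obtain a seed, and apply a seeded extractor.

### Connection with Sampling

Trevisan and Vadhan [TV] built extractors for distributions sampled by small Boolean circuits, under a hardness assumption. Cheraghchi and Shokrollahi [CS] showed that varieties of constant co-dimension over large fields can be sampled almost uniformly, so that extractors for samplable distributions apply to them. Theorem 1.1 is unconditional and allows linear co-dimension.

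It also gives an arithmetic analogue of [TV]. Consider an arithmetic circuit with $n$ outputs and uniformly random inputs, conditioned on any set of its gates being zero. Let $N\ge n$ bound the total number of inputs and binary product gates. With one variable for each of these, the output is an $(N,2)$-source. Hence we can extract from it as soon as its min-entropy exceeds a constant times $N\log N+\log q$, whatever the degree of the circuit.

## 2. Preliminaries and Basic Facts

Varieties are taken over $\overline{\mathbb F}_q$ and may be reducible. The *degree* is the sum of the degrees of all components.

**Lemma 2.1** [HS, Cha]. *Let $V\subseteq\mathbb A^M$ be a variety of dimension at most $w$, and let $T\ge1$.*

1. *A subvariety cut out of $V$ by polynomials of degree at most $T$ has degree at most $T^w\deg V$.*
2. *$|V\cap\mathbb F_q^M|\le q^w\deg V$.*
3. *The polynomials of degree at most $T$ induce a space of functions on $V$ of dimension at most $\binom{T+w}{w}\deg V$.*

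Let $R_t$ be the space of polynomials of degree less than $t$ in each variable. For a set $Z$, let $h_Z(t)$ be the dimension of the space of functions on $Z$ induced by $R_t$. As with the finite degree closure of [NW], let $\mathrm{cl}_t(Z)$ be the zero set of those elements of $R_t$ that vanish on $Z$. It is defined over $\mathbb F_q$ if $Z$ is stable under Frobenius.

A variety of dimension $w$ has $w$ coordinates that are algebraically independent on it. Also, $Z$ and $\mathrm{cl}_t(Z)$ have the same value of $h(t)$. So for nonempty $Z$,
$$t^{\dim \mathrm{cl}_t(Z)}\le h_Z(t).\tag{2}$$
If $\varphi\colon V\to\mathbb A^n$ is a polynomial map of degree at most $e$, with $e\ge1$, then Lemma 2.1(3) gives
$$h_{\varphi(V)}(t)\le (net)^{\dim V}\deg V.\tag{3}$$

Next we recall what we need from $\ell$-adic cohomology; general references are [BBD, KW]. Fix a nontrivial additive character $\psi$ of $\mathbb F_q$. Let $\mathcal L_g$ be the associated Artin–Schreier sheaf of a polynomial $g$, and put
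$$h^i(Y,g)=\dim H^i_c(Y,\mathcal L_g),\qquad B(Y,g)=\sum_i h^i(Y,g).$$
A complex $K$ lies in ${}^pD^{\le m}$ if and only if $\dim\operatorname{supp}\mathcal H^i(K)\le m-i$ for all $i$.

**Theorem 2.2.**

1. *(Deligne [Del].) If $Y$ and $g$ are defined over $\mathbb F_q$, then $\big|\sum_{v\in Y(\mathbb F_q)}\psi(g(v))\big|\le\sum_i h^i(Y,g)\,q^{i/2}$.*
2. *([KL].) The Fourier transform in $b$ of the coordinates of an affine space, shifted by $[b]$, is exact for the perverse $t$-structure. In particular, if $Q$ is perverse on an affine space and $\xi$ is a general linear form, then $H^i_c(Q\otimes\mathcal L_\xi)=0$ for $i\ne0$.*
3. *(Generic base change.) If $Q$ is perverse on an affine space and $\Lambda$ is a general affine subspace of co-dimension $r$, then $Q|_\Lambda[-r]$ is perverse.*
4. *(Artin [BBD].) If $\pi$ is an affine morphism, then $R\pi_!$ preserves ${}^pD^{\ge0}$.*

**Theorem 2.3.** *Let $Y\subseteq\mathbb A^M$ have dimension $w$ and be defined by $r=M-w$ polynomials $g_1,\dots,g_r$.*

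1. *(Artin and Deligne; see [Ka2, Appendix] and [WZ].) We have $h^i(Y,g)=0$ for $i<w$. For $i>w$ and a general hyperplane $H$, we have $h^i(Y,g)\le h^{i-2}(Y\cap H,g)$.*
2. *(Katz [Ka1, Théorème 5.1.1].) Suppose that $g_1,\dots,g_r,g$ are general of degrees $d_1,\dots,d_r,T$, with $T$ prime to $q$. Then $h^w(Y,g)$ is $d_1\cdots d_r$ times the absolute value of the coefficient of $x^w$ in*
$$\frac{(1+x)^M}{(1+Tx)\prod_i(1+d_ix)}.$$

Finally, a distribution has *min-entropy* at least $\kappa$ if all its probabilities are at most $2^{-\kappa}$. Closeness refers to statistical distance. Let $S\in\mathbb F_q^a$ and $U$ be random variables, and let $S'$ be uniform on $\mathbb F_q^a$ and independent of $U$. By Fourier inversion, the distance between $(S,U)$ and $(S',U)$ is at most
$$\sum_{\lambda\in\mathbb F_q^a\setminus\{0\}}\ \sum_u\big|\mathbb E\big[\psi(\langle\lambda,S\rangle)\,\mathbf 1_{U=u}\big]\big|.\tag{4}$$

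**Theorem 2.4** [GUV]. *For each constant $\alpha>0$, all integers $\kappa\le M$ and all $\zeta>0$, there is an explicit function of an $M$-bit input and a seed of $O(\log(M/\zeta))$ bits, with at least $(1-\alpha)\kappa$ output bits, such that the following holds. If the input has min-entropy at least $\kappa$ and the seed is uniform and independent of it, then the output is $\zeta$-close to uniform.*

## 3. The Hilbert Function of the Rational Points

In this section we relate the number of rational solutions of a system to the number of low-degree polynomials that vanish on them. The result holds over every finite field.

**Theorem 3.1.** *There is an absolute constant $c_0\ge1$ with the following property. Let $X\subseteq\mathbb F_q^N$ be the nonempty zero set of polynomials of degree at most $d$, where $d\ge2$. For every integer $1\le t<q$,*
$$h_X(t)\le d^{c_0N}\,t^{\,j},\qquad\text{where}\quad j=\left\lfloor\frac{\log(2^N|X|)}{\log(q/t)}\right\rfloor .$$

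We work in $R=\mathbb F_q[x_1,\dots,x_N]$. The Hasse derivative $\partial^\beta G$ is the coefficient of $\tau^\beta$ in $G(x+\tau)$. If all $\beta_i<q$, it commutes with multiplication by $q$-th powers. Consider the linear functionals
$$\lambda_{g,\beta}(G)=\sum_{x\in X}g(x)\,\partial^\beta G(x).$$
We will count these in two ways. The first lemma combines the Chevalley–Warning identity with Bernstein's count of the derivatives of a rational function (see [Lyu] for a version of that count in all characteristics).

**Lemma 3.2.** *The restrictions to $R_q$ of the functionals $\lambda_{g,\beta}$, for $g\in R_{2t}$ and $\beta\in[0,t)^N$, span a space of dimension at most $d^{O(N)}t^N$.*

*Proof.* A point outside $X$ satisfies $N+1$ random linear combinations of the equations with probability $q^{-N-1}$. So we may assume that $X$ is defined by at most $N+1$ nonzero polynomials $f_i$. Its indicator function is
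$$\prod_i(1-f_i^{q-1})=\sum_I(-1)^{|I|}F_I^{q-1},\qquad F_I=\prod_{i\in I}f_i .$$
Write $[x^\alpha]H$ for a coefficient of a polynomial $H$. Then
$$\sum_{x\in\mathbb F_q^N}H(x)=(-1)^N\sum_{v\in\mathbb Z_{\ge1}^N}[x^{(q-1)v}]H.$$
For $G\in R_q$, the polynomial $F_I^{q-1}g\,\partial^\beta G$ has degree at most $4Nd(q-1)$. Hence $\lambda_{g,\beta}(G)$ is a signed sum, over the $d^{O(N)}$ pairs $(I,v)$ with $|v|\le4Nd$, of the terms
$$[x^{qv-\mathbf 1}]\big(x^{v-\mathbf 1}gF_I^{q-1}\,\partial^\beta G\big),$$
where $\mathbf 1=(1,\dots,1)$.

We may integrate by parts:
$$[x^{qv-\mathbf 1}](H\,\partial^\beta G)=(-1)^{|\beta|}\,[x^{qv-\mathbf 1}](G\,\partial^\beta H).$$
It suffices to check this in one variable, for $H=x^\alpha$ and $G=x^\kappa$ with $\alpha=qv+\beta-1-\kappa$. Since $\beta<q$, we have $\binom\alpha\beta=\binom{\beta-1-\kappa}{\beta}=(-1)^\beta\binom\kappa\beta$ in $\mathbb F_q$, as required.

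It remains to bound, for fixed $(I,v)$, the dimension of the span of the polynomials
$$\partial^\beta(x^{v-\mathbf 1}gF_I^{q-1})=F_I^q\,\partial^\beta(x^{v-\mathbf 1}g/F_I).$$
Put $\theta_i=1/f_i(x)$. The expansion
$$\frac1{f_i(x+\tau)}=\sum_{r\ge0}\theta_i^{r+1}\big(f_i(x)-f_i(x+\tau)\big)^r$$
shows that $\partial^\beta(x^{v-\mathbf 1}g/F_I)$ is a polynomial of degree $O(Ndt)$ in $x$ and the $\theta_i$. The variety $\{\theta_if_i(x)=1:\ i\in I\}$ has dimension $N$ and degree at most $(d+1)^{N+1}$. By Lemma 2.1(3), the span has dimension at most
$$(d+1)^{N+1}\binom{O(Ndt)}{N}\le d^{O(N)}t^N.\qquad\square$$

Let $J_t$ be the ideal of polynomials $G$ such that $\partial^\beta G$ vanishes on $X$ for all $\beta\in[0,t)^N$. By the Chinese remainder theorem these $|X|t^N$ conditions are independent.

**Lemma 3.3.** *There is a set $U\subseteq[0,t)^N$ of size at most $2^Nt^j$ such that $R=J_t+\sum_{u\in U}x^{qu}R_q$.*

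*Proof.* Fix a monomial order. Call a monomial *standard* for an ideal if it is not the leading monomial of any element of the ideal. Standard monomials form a basis of the quotient, and their divisors are standard. Let $U$ be the set of $u$ for which $x^{qu}$ is standard for $J_t$. This gives the decomposition of $R$. Since $(x_i^q-x_i)^t\in J_t$, we have $U\subseteq[0,t)^N$. It suffices to show that the support $I$ of any $u\in U$ has size at most $j$.

Let $\alpha\in[0,q)^N$ be supported on $I$, so that $x^\alpha$ is standard for $J_t$. Let $\beta\in[0,t)^N$ be supported outside $I$. We claim that $x^{\alpha+\beta}$ is standard for $J_{2t}$. Otherwise it is the leading monomial of some $G\in J_{2t}$. Then $\partial^\beta G\in J_t$. As the supports are disjoint, $\partial^\beta x^{\alpha+\beta}=x^\alpha$, so $\partial^\beta G$ has leading monomial $x^\alpha$. This is a contradiction.

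Counting the monomials $x^{\alpha+\beta}$ gives $q^{|I|}t^{N-|I|}\le|X|(2t)^N$, and therefore $|I|\le j$. $\square$

**Proof of Theorem 3.1.** The functionals $\lambda_{g,\beta}$ on $R$, for $g\in R_t$ and $\beta\in[0,t)^N$, span a space of dimension exactly $h_X(t)\,t^N$, by the independence noted above. Each element of this space vanishes on $J_t$, so it is determined by its restrictions to the spaces $x^{qu}R_q$ with $u\in U$. Since $x^{qu}=x^u$ on $X$,
$$\lambda_{g,\beta}(x^{qu}G)=\lambda_{x^ug,\beta}(G),$$
and $x^ug\in R_{2t}$. The two lemmas now give $h_X(t)\,t^N\le 2^Nt^j\cdot d^{O(N)}t^N$. $\square$

## 4. An Exponential Sum Problem

In this section we prove the estimate that will produce the seed. Let $k\le N$ and $L$ be positive integers with $(2N)^N\le L^k$. In particular $2N\le L$. We write $A\lesssim A'$ for $A\le L^{O(k)}A'$, and say that a polynomial has *low degree* if its degree is $L^{O(1)}$. The constants implied in a conclusion depend only on those implied in the hypotheses.

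**Definition 4.1.** A set $Y=Y_1\setminus Y_2\subseteq\mathbb A^M$, with $M=O(N)$, is *admissible* if:

- $Y_1$ and $Y_2$ are zero sets of low-degree polynomials;
- for some $w=O(k)$, the set $Y_1$ lies in a variety $Y_0$ of dimension at most $w$ defined by $M-w$ low-degree polynomials, the product of whose degrees is $\lesssim1$.

Admissibility is preserved by adding low-degree equations and by taking products of a bounded number of sets.

General bounds on Betti numbers would give $L^{O(N)}$ for such a set, and we need $L^{O(k)}$. We obtain this by the specialization method of Wan and Zhang [WZ].

**Lemma 4.2.** *Let $Y$ be admissible and let $g$ have low degree. Then $\deg\overline Y\lesssim1$, $\ |Y\cap\mathbb F_q^M|\lesssim q^{\dim Y}$, and $B(Y,g)\lesssim1$.*

*Proof.* The closure $\overline Y$ is a union of components of $Y_1$. So the first two claims follow from Bézout's inequality and Lemma 2.1.

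For the third, first let $Y$ have dimension $w$ and be defined by $r=M-w$ polynomials of degrees at most $d_1,\dots,d_r$. Let $T$ be prime to $q$ and at least $\max(d_1,\dots,d_r,\deg g)$. We claim that
$$h^w(Y,g)\le4^Md_1\cdots d_r\,T^w.\tag{5}$$
For general polynomials of these degrees, this follows from Theorem 2.3(2).

Let $S$ be the affine space of all tuples $(g_1,\dots,g_r,g)$ with these degree bounds, and let $\pi\colon\mathcal Y\to S$ be the universal zero set. Solving for the constant terms of the $g_i$ shows that $\mathcal Y$ is smooth of dimension $\dim S+w$. By Theorem 2.2(4), $R\pi_!\mathcal L_g[\dim S+w]$ lies in ${}^pD^{\ge0}$. Its lowest possible cohomology sheaf, $\mathcal F=R^w\pi_!\mathcal L_g$, therefore has no local sections supported in positive co-dimension. So $\mathcal F$ embeds in $\iota_*\iota^*\mathcal F$, where $\iota$ is the inclusion of a dense open set on which $\mathcal F$ is lisse. As $S$ is smooth, every stalk of $\iota_*\iota^*\mathcal F$ has dimension at most the generic rank. This proves (5).

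By Theorem 2.3(1), each of the other Betti numbers is zero or is bounded by the middle one of a linear section. Hence
$$B(Y,g)\le(w+1)\,4^Md_1\cdots d_r\,T^w.\tag{6}$$

Now let $Y$ be any admissible set. Excision gives $B(Y,g)\le B(Y_1,g)+B(Y_1\cap Y_2,g)$, so we may assume that $Y$ is closed in $Y_0$. It is then cut out of $Y_0$ by $w+1$ general linear combinations $p_0,\dots,p_w$ of its equations. For any locally closed $Z$ and any polynomial $p$, excision also gives
$$B(Z\cap\{p=0\},g)\le B(Z,g)+B(Z\cap\{p\ne0\},g).$$
Applying this to each $p_i$ in turn, we get
$$B(Y,g)\le\sum_{I\subseteq\{0,\dots,w\}}B\Big(Y_0\cap\Big\{\prod_{i\in I}p_i\ne0\Big\},\,g\Big).$$
Each nonempty set on the right becomes a complete intersection of dimension $w$ in $\mathbb A^{M+1}$ once we add the low-degree equation $x_{M+1}\prod_{i\in I}p_i=1$. By (6), each of the $2^{w+1}$ terms is $\lesssim1$. $\square$

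Let $E=\lceil\sqrt q\rceil$ and $\sigma(y)=(y_1^E,\dots,y_b^E)$, where $1\le b\le k$. The next lemma uses powering in the way that Parvaresh–Vardy codes do (see [GUV]).

**Lemma 4.3.** *If $\Sigma\subseteq\mathbb A^{2b}$ is a variety of degree $\lesssim1$, then the number of $y\in\mathbb F_q^b$ with $(y,\sigma(y))\in\Sigma$ is $\lesssim q^{\dim\Sigma/2}$.*

*Proof.* Every function on the set of such $y$ is a polynomial with individual degrees less than $q\le E^2$. Writing the exponents in base $E$ expresses it as $G(y,\sigma(y))$ with $G\in R_E$. So the set has at most $h_\Sigma(E)$ elements, and (3) gives $h_\Sigma(E)\le(2bE)^{\dim\Sigma}\deg\Sigma$. $\square$

We now take the inner product of $\sigma(y)$ with a second block $z$, much as [TV] combine a hard function of one block with another block. The use of the Fourier transform to stratify exponential sums is due to Katz, Laumon and Fouvry [KL, FK]. Our task is to control the *degree* of the exceptional set. For this we pass to a tensor power, in the spirit of the moment method of [Xu], and take general linear sections, as in [SFFK].

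**Proposition 4.4.** *Let $Y$ be admissible and let $(y,z)\colon Y\to\mathbb A^b\times\mathbb A^b$ be a low-degree map, both defined over $\mathbb F_q$. If all fibers of the map have dimension at most $f$, then*
$$\Big|\sum_{v\in Y(\mathbb F_q)}\psi\big(\langle\sigma(y(v)),z(v)\rangle\big)\Big|\ \lesssim\ q^{15b/8+2f}.$$

*Proof.* Let $Y_y$ denote the fiber over $y\in\mathbb A^b$. Let $K$ be the unshifted Fourier transform of $R(y,z)_!\overline{\mathbb Q}_\ell$ in the coordinates $z$. Its stalk at $(y,s)\in\mathbb A^{2b}$ is $R\Gamma_c(Y_y,\mathcal L_{\langle s,z\rangle})$. The complex $R(y,z)_!\overline{\mathbb Q}_\ell$ has no cohomology above degree $2f$, so it lies in ${}^pD^{\le2b+2f}$. By Theorem 2.2(2),
$$\dim\operatorname{supp}\mathcal H^i(K)\le3b+2f-i.\tag{7}$$
Let $Q_i={}^p\mathcal H^i(K^{\otimes4})$. Let $\Sigma$ be the union of the closed supports of the $Q_i$ with $i\ge7b$. We establish three properties of $\Sigma$.

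*Outside $\Sigma$, the stalks of $K$ lie in degrees less than $7b/4$.* There $K^{\otimes4}$ lies in ${}^pD^{\le7b-1}$, so its stalks lie in degrees less than $7b$. A nonzero stalk of $K$ in degree $i$ gives a nonzero stalk of $K^{\otimes4}$ in degree $4i$.

*The dimension of $\Sigma$ is at most $7b/4+2f$.* By (7), the closure of the union of the supports of the $\mathcal H^i(K)$ with $i\ge5b/4$ has at most this dimension. On its complement, $K^{\otimes4}$ has stalks in degrees less than $5b$, and so lies in ${}^pD^{\le7b-1}$. Hence that complement is disjoint from $\Sigma$.

*The degree of $\Sigma$ is $\lesssim1$.* Fix $r\le2b$, and let $D$ be the total degree of the $r$-dimensional components of $\Sigma$. A general affine subspace $\Lambda$ of co-dimension $r$ meets these components in $D$ distinct points. Each is an isolated point of the support of one of the sheaves $Q_i'=Q_i|_\Lambda[-r]$, which are perverse by Theorem 2.2(3). It therefore contributes a nonzero skyscraper direct summand to that sheaf.

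Let $\xi$ be a general linear form on $\Lambda$. By Theorem 2.2(2), each $Q_i'\otimes\mathcal L_\xi$ has compactly supported cohomology only in degree zero. So the perverse spectral sequence degenerates, and
$$D\le\sum_i\dim H^0_c(\Lambda,Q_i'\otimes\mathcal L_\xi)=\sum_i\dim H^i_c(\Lambda,K^{\otimes4}\otimes\mathcal L_\xi).$$
By base change and the Künneth formula, the right side equals $B(Y',g)$, where
$$Y'=\{(v_1,\dots,v_4,s)\in Y^4\times\mathbb A^b:\ y(v_1)=\dots=y(v_4),\ (y(v_1),s)\in\Lambda\},$$
$$g=\langle s,z(v_1)+\dots+z(v_4)\rangle+\xi(y(v_1),s).$$
The set $Y'$ is admissible, so $D\lesssim1$ by Lemma 4.2. Summing over $r$ proves the third property.

Now split the sum in the proposition according to the value of $y\in\mathbb F_q^b$. If $(y,\sigma(y))\notin\Sigma$, the sum over $Y_y(\mathbb F_q)$ is $\lesssim q^{7b/8}$, by the first property, Theorem 2.2(1) and Lemma 4.2. Here $\sigma(y)$ is a constant, so the large exponent $E$ does not affect the Betti numbers.

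By Lemma 4.3, the number of remaining values of $y$ is $\lesssim q^{7b/8+f}$. Each contributes at most $|Y_y(\mathbb F_q)|\lesssim q^{b+f}$, since $\dim Y_y\le b+f$. Adding the two contributions gives the bound. $\square$

## 5. Extracting from Rational Points on Varieties

We can now describe and analyze the extractor. We may assume that $\gamma$ is rational. Set
$$\epsilon=\gamma/10^4,\qquad b=\lceil\gamma k/10\rceil,\qquad a=\lfloor b/16\rfloor,\qquad L=\lceil q^\eta\rceil,\qquad t=L^{c_1}.$$
The integers $c_1$ and $1/\eta$, and then the constants $c$ and $C$, are chosen in this order as functions of $\gamma$.

Implied constants in this section do not depend on $\eta$ or $C$. Since $L\le q^{2\eta}$, we can take $\eta$ small enough that each of the finitely many factors $L^{O(k)}$ below is at most $q^{\epsilon k}$. Put $\Delta=d^{c_0N}$. For large $C$, condition (1) gives
$$(2N)^N\Delta^{\log(2N/k)}\le q^{\eta k}\le L^k.\tag{8}$$
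In particular Section 4 applies, $d\le L$, and $q\ge n$. For large $C$ we also have $2(a+b)\le\gamma k/4$.

Fix distinct elements $\alpha_1,\dots,\alpha_n\in\mathbb F_q$. Let $e_j$ be the least power of the $j$-th prime that is at least $t$, so that $e_j=L^{O(1)}$. Define
$$\mathsf{Cond}(x)=\Big(\sum_{j=1}^n\alpha_j^{\,i-1}x_j^{e_j}\Big)_{i=1,\dots,k}.$$

> **Algorithm 1: $\mathsf{Ext}$**
>
> **Input:** $x\in\mathbb F_q^n$.
>
> 1. Write $\mathsf{Cond}(x)=(y,z,u)$, where $y,z\in\mathbb F_q^{a+b}$.
> 2. Compute $S=(S_1,\dots,S_a)$, where $S_i=\sum_{j=1}^{a+b}\alpha_j^{\,i-1}\,y_j^{E}z_j$.
> 3. Read $S$ as an integer in $[0,q^a)$ and keep its lowest $\lfloor(a/2)\log q\rfloor$ bits.
> 4. With these bits as the seed, apply the function of Theorem 2.4 to a binary encoding of $u$. Use $\alpha=\gamma/2$, $\kappa=\lfloor(1-\gamma/2)k\log q\rfloor$ and $\zeta=q^{-2ck}$.

For small $c$ and large $C$, the seed is long enough and the output has at least $(1-\gamma)k\log q$ bits. The running time is polynomial in $n$ and $\log q$.

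Fix an $(N,d)$-source of min-entropy at least $k\log q$, given by $X$ and $P$. We first cut $X$ into pieces of known size on which $P$ is nearly injective. Since $|X|\ge q^k$, there is an integer $s\ge0$ such that $\mu=|X|q^{-s}$ satisfies
$$q^{(1-4\epsilon)k}\le\mu<q^{(1-4\epsilon)k+1}.$$
A *piece* is a set $X'=X\cap H^{-1}(0)$, where $H\colon\mathbb F_q^N\to\mathbb F_q^s$ is an affine map. A point of $X'$ is *private* if no other point of $X'$ has the same image under $P$. The piece is *good* if $\mu/2\le|X'|\le2\mu$ and at most $\mu q^{-\epsilon k}$ of its points are not private.

**Proposition 5.1.** *The uniform distribution on $X$ is $2q^{-\epsilon k}$-close to a convex combination of uniform distributions on good pieces.*

*Proof.* Choose $H$ uniformly. The events $v\in X'$, for $v\in X$, are pairwise independent and have probability $q^{-s}$. So $|X'|$ has mean $\mu$ and variance at most $\mu$. By the min-entropy assumption, the expected number of points that are not private is at most
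$$q^{-2s}|X|^2q^{-k}=\mu^2q^{-k}\le\mu q^{-3\epsilon k}.$$
By the inequalities of Chebyshev and Markov, the piece fails to be good with probability at most $4/\mu+q^{-2\epsilon k}\le2q^{-2\epsilon k}$.

The uniform distribution on $X$ is the combination of the uniform distributions on the pieces with weights $\Pr[H]\,|X'|/\mu$. Since $\mathbb E|X'|^2\le2\mu^2$, the Cauchy–Schwarz inequality bounds the total weight of the pieces that are not good by $2q^{-\epsilon k}$. $\square$

From now on, fix a good piece $X'$. Theorem 3.1 lets us replace its defining variety by one of nearly the right dimension.

**Proposition 5.2.** *There is a closed admissible set $W\subseteq\mathbb A^N$, defined over $\mathbb F_q$, with $W(\mathbb F_q)=X'$ and $\dim W\le(1-\epsilon)k$. The implied constants depend only on $\epsilon$.*

*Proof.* Let $j=\lfloor(1-2\epsilon)k\rfloor$ and $i_0=\lfloor\epsilon k\rfloor\ge\epsilon k/2$. For $i\ge i_0$, put $t_i=\lfloor\Delta^{1/i}\rfloor+1$. By (8), $t_i\le2L^{2/\epsilon}$, which is at most $q^\epsilon$ for small $\eta$. For large $C$ we have $2^N|X'|\le q^{(1-3\epsilon)k}$, and so
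$$\frac{\log(2^N|X'|)}{\log(q/t_i)}\le\frac{1-3\epsilon}{1-\epsilon}\,k\le(1-2\epsilon)k.$$
The piece $X'$ is defined by equations of degree at most $d$. Theorem 3.1 therefore gives $h_{X'}(t_i)\le\Delta t_i^{\,j}<t_i^{\,j+i}$. By (2),
$$\dim\mathrm{cl}_{t_i}(X')<j+i.$$
Let $W$ be the subvariety of $\mathrm{cl}_{t_{i_0}}(X')$ cut out by the equations of $X'$. It has low-degree equations over $\mathbb F_q$, its set of rational points is $X'$, and its dimension is at most $j+i_0\le(1-\epsilon)k$.

It remains to find the variety $Y_0$ of Definition 4.1. For $i=N-j,\ N-j-1,\dots,i_0+1$ in turn, choose a general $g_i\in R_{t_i}$ that vanishes on $X'$. By induction, the zero set of the earlier choices has dimension at most $j+i$. None of its components of dimension $j+i$ lies in $\mathrm{cl}_{t_i}(X')$, so $g_i$ brings the dimension down to at most $j+i-1$.

We obtain $N-j-i_0$ polynomials that vanish on $W$ and whose zero set has dimension at most $j+i_0$. The product of their degrees is at most
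$$\prod_{i=i_0+1}^{N-j}N\Delta^{1/i}\le N^N\Delta^{\ln(N/i_0)}\le N^N\Delta^{\log(2N/k)+\log(1/\epsilon)}\lesssim1,$$
again by (8). $\square$

By (3) and Lemma 4.2, we have $h_{P(W)}(t)\le L^{c_2k}\,t^{(1-\epsilon)k}$ for a constant $c_2$ that depends only on $\epsilon$. We fix $c_1>c_2/\epsilon$, so that
$$h_{P(W)}(t)<t^k.\tag{9}$$
Let $\varphi=\mathsf{Cond}\circ P\colon W\to\mathbb A^k$. This is a low-degree map.

The map $\mathsf{Cond}$ and the next argument are due to Dvir, Kollár and Lovett [DKL], and were used for extraction in [GVJZ]. In those works the exponents exceed the degree of the variety. Using (9) allows much smaller ones.

**Proposition 5.3.** *Every fiber of $\varphi$ contains $\lesssim1$ private points of $X'$.*

*Proof.* We first show that $\mathsf{Cond}$ has finite fibers on $Z=\overline{P(W)}$. Otherwise some fiber contains a curve. A branch of that curve at infinity gives Laurent series $x_1,\dots,x_n$, at least one with a pole, that satisfy the equations of $Z$ and make $\mathsf{Cond}(x)$ constant.

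Let $\nu=\min_je_j\operatorname{ord}(x_j)<0$, and let $I$ be the set of indices that attain this minimum. The terms of order $\nu$ in $\mathsf{Cond}(x)$ cancel. Any $k$ columns of the matrix $(\alpha_j^{i-1})$ are independent, so $|I|>k$.

By (9), some nonzero element of $R_t$ in $k$ of the variables indexed by $I$ vanishes on $Z$. Two distinct monomials $x^\beta$ and $x^{\beta'}$ of it must have the same order, so $\sum_j(\beta_j-\beta'_j)/e_j=0$. The $e_j$ are pairwise coprime, so $e_j$ divides $\beta_j-\beta_j'$ for each $j$. As $|\beta_j-\beta_j'|<t\le e_j$, we get $\beta=\beta'$, a contradiction.

It follows that $P$ is constant on each irreducible component of a fiber of $\varphi$. Such a component contains at most one private point. The fiber is admissible, so it has $\lesssim1$ components. $\square$

The fibers of $\varphi$ may still have large dimension. The next proposition removes those that do.

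**Proposition 5.4.** *Let $f=\lceil6\epsilon k\rceil$. There is an admissible set $Y\subseteq W$, defined over $\mathbb F_q$, on which all fibers of $\varphi$ have dimension at most $f$, and such that $|X'\setminus Y(\mathbb F_q)|\le2\mu q^{-\epsilon k}$.*

*Proof.* Let $Z_0\subseteq\mathbb A^k$ be the closure of the set of points whose fiber has dimension at least $f$. If $Z_0$ is empty, take $Y=W$.

Otherwise, each component $Z$ of $Z_0$ is dominated by an irreducible subvariety of $W$ of dimension at least $\dim Z+f$. A general hyperplane lowers by one both the dimension of this subvariety and that of its general fiber, so the section still dominates $Z$. We can repeat this $f$ times. Hence $Z_0\subseteq\overline{\varphi(W\cap\Lambda)}$ for a general affine subspace $\Lambda$ of co-dimension $f$.

We have $\dim(W\cap\Lambda)\le(1-7\epsilon)k$. So (3) gives $h_{Z_0}(T)\lesssim T^{(1-7\epsilon)k}$, uniformly in $T$. Choose $T=L^{O(1)}$ large enough that $h_{Z_0}(T)\le T^{(1-6\epsilon)k}$, and put $Z_1=\mathrm{cl}_T(Z_0)$. This variety is defined by low-degree equations over $\mathbb F_q$. By (2) and Lemma 2.1, it has dimension at most $(1-6\epsilon)k$ and degree $\lesssim1$.

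The set $Y=W\setminus\varphi^{-1}(Z_1)$ is admissible and satisfies the condition on fibers. By Lemma 2.1(2) and Proposition 5.3, the number of private points outside $Y$ is $\lesssim q^{(1-6\epsilon)k}$, and hence at most $\mu q^{-\epsilon k}$. At most $\mu q^{-\epsilon k}$ points are not private. $\square$

**Proof of Theorem 1.1.** By Proposition 5.1, it suffices to analyze the algorithm on input $P(v)$, where $v$ is uniform on a good piece $X'$. Write $\varphi(v)=(y,z,u)$, and let $S$ be as in Algorithm 1.

We first show that $S$ is nearly uniform and independent of $u$. Take $Y$ and $f$ from Proposition 5.4. Replacing $X'$ by $Y(\mathbb F_q)$ changes the distribution of $v$ by at most $4q^{-\epsilon k}$, and $|Y(\mathbb F_q)|\ge\mu/4$.

For nonzero $\lambda\in\mathbb F_q^a$, we have
$$\langle\lambda,S\rangle=\sum_{j=1}^{a+b}\omega_j\,y_j^Ez_j,\qquad \omega_j=\sum_{i=1}^a\lambda_i\alpha_j^{\,i-1}.$$
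Fewer than $a$ of the $\omega_j$ vanish. Choose a set $J$ of $b$ indices with $\omega_j\ne0$. Fix the values of the $k-2b$ coordinates of $\varphi$ other than $y_j$ and $z_j$ for $j\in J$. In particular, this fixes $u$.

These equations cut out an admissible subset of $Y$. On it, the map $\big((y_j)_{j\in J},(\omega_jz_j)_{j\in J}\big)$ has fibers of dimension at most $f$, and the terms of $\langle\lambda,S\rangle$ with $j\notin J$ are constant. By Proposition 4.4, the sum of $\psi(\langle\lambda,S\rangle)$ over its rational points is $\lesssim q^{15b/8+2f}$ in absolute value. Summing over the fixed values and over $\lambda$, the quantity (4) is
$$\lesssim\ \frac{q^{a}\cdot q^{k-2b}\cdot q^{15b/8+2f}}{\mu}\ \le\ q^{\,a-b/8+2f+4\epsilon k}\ \le\ q^{-45\epsilon k}.$$
The last step uses $a\le b/16$, $\ b\ge1000\epsilon k$ and $2f\le13\epsilon k$. Thus, for $v$ uniform on $X'$, the pair $(S,u)$ is $O(q^{-\epsilon k})$-close to $(S',u)$, where $S'$ is uniform and independent of $u$. The bits taken from $S'$ in Step 3 are $q^{-a/2}$-close to uniform.

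Next we bound the entropy of $u$. Conditioning on $v$ being private changes its distribution by at most $2q^{-\epsilon k}$. After this conditioning, Proposition 5.3 shows that each value of $u$ has probability
$$\lesssim\ q^{2(a+b)}/\mu\ \le\ q^{-(1-\gamma/4-4\epsilon)k}.$$
So $u$ is $2q^{-\epsilon k}$-close to a distribution of min-entropy at least $(1-\gamma/2)k\log q$.

By Theorem 2.4, the output is within distance $O(q^{-\epsilon k})+q^{-2ck}$ of uniform. For small $c$ and large $C$, this is at most $q^{-ck}$. $\square$

## 6. Concluding Remarks

At constant entropy rate, our field size is polynomial in $n$ and $d$. We have not reached fields of constant size, which [GVJZ] also ask about. The main obstacle is that the equations supplied by Theorem 3.1 have total degree of order at least $N$, which puts a factor $N^N$ in the Betti numbers. Over $\mathbb F_2$, extractors for constant-degree varieties of every constant rate would give new circuit lower bounds [GKW].

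For $d=2$, condition (1) asks for $O(N\log N)$ bits of min-entropy. Lowering this to $o(N)$ would require a breakthrough. Indeed, suppose that $\mathsf{Ext}$ works for $(N,2)$-sources on $\mathbb F_q^n$ with $n-1$ bits of min-entropy, and restrict its first output bit to $\{0,1\}^n$. If this Boolean function had a circuit with at most $N-n$ binary gates, then the uniform distribution on its larger level set would be such a source, and the bit would be constant on it. So $n=o(N)$ would give a superlinear circuit lower bound. It remains open whether the factor $\log N$ between our bound and this barrier can be removed.
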